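# Exact percolation probabilities on random quadrangulations and bipartite Boltzmann maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the site percolation probability on the uniform infinite half-planar quadrangulation. With closed boundary it equals $(1-\frac5{9p})_+$. We then pass to the full plane. For every critical bipartite Boltzmann map, and for site, bond and mixed site–bond percolation, we find the critical curve, the percolation probability and the subcritical mean cluster size. On the uniform infinite planar quadrangulation the site threshold is $5/9$, and above it the density of vertices in infinite clusters is $p\sqrt{(9p-5)/(3p+1)}$. The critical exponents are $\beta=1/2$, $\gamma=3$ and $\delta=7$ whenever face degrees are bounded. We also find them for dilute maps with large faces.

## 1. Introduction

### Previous results

Björnberg and Stefánsson [5] proved that the site percolation threshold of the uniform infinite half-planar quadrangulation (UIHPQ) lies in $[0.5511,0.5581]$. Richier [18] proved that it equals $5/9$, with no percolation at criticality. Budd and Curien [10] found the site threshold for all dilute critical bipartite Boltzmann maps of the half-plane.

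In the full plane, Angel [1] found the site threshold of the uniform infinite planar triangulation (UIPT). Ménard and Nolin [17] found the thresholds of the uniform infinite planar map and the bond threshold of the uniform infinite planar quadrangulation (UIPQ). Clusters in finite Boltzmann maps are studied in [3] for triangulations, and in [12] for bond percolation on bipartite maps. See also [11].

Exact site percolation probabilities were known for triangulations, by Angel and Curien [2] in the half-plane and by Ménard [16] in the plane. For the UIPT, Ménard also obtained $\beta=1/2$ and the critical volume tail $n^{-1/7}$. The tail $n^{-1/6}$ for the perimeter of the hull is in [14].

### New results

The first theorem is in the setting of [5]. Identify the boundary of the UIHPQ with $\mathbb Z$. The vertex $0$ is open and the vertices $1,2,\dots$ are closed. Independently, each of $-1,-2,\dots$ is open with probability $b$, and each inner vertex is open with probability $p$. Let $\theta(p,b)$ be the probability that the open cluster of $0$ is infinite.

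**Theorem 1.** Let $0\le b<1$. Then $\theta(p,b)=0$ for $p\le 5/9$, and
$$\theta(p,b)=\frac{9p-5}{9p-5b}\qquad\text{for }p>5/9 .$$

In the plane we allow mixed percolation. Vertices are open with probability $p$ and edges with probability $r$, all independently. An edge is *active* if it and both its ends are open. Clusters are the components of the graph of open vertices and active edges. Site percolation is the case $r=1$.

Let $\rho$ be the root vertex. Let $\mathbb P^*$ be the law conditioned on the root edge being active, let $C$ be the cluster of that edge, and let $|C|$ be its number of vertices. Put
$$\Theta=p^2r\,\mathbb P^*(|C|=\infty),\qquad \chi=\mathbb E^*|C|,\qquad 
\vartheta=\frac{\mathbb E[\mathbf 1\{\rho\text{ is in an infinite cluster}\}/\deg\rho]}{\mathbb E[1/\deg\rho]}.$$
Thus $\Theta$ is the density of edges in infinite clusters. Since the root vertex is biased by its degree, $\vartheta$ is the corresponding density of vertices.

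**Theorem 2.** Site percolation on the UIPQ almost surely has an infinite cluster if $p>5/9$, and almost surely has none if $p\le5/9$. For $p\ge5/9$,
$$\Theta=\frac{(3p+1)^{3/2}(9p-5)^{1/2}}{16},\qquad \vartheta=p\sqrt{\frac{9p-5}{3p+1}} .$$
For $0<p<5/9$,
$$\chi=\frac{4}{(1+\sqrt{1-p})\,(3\sqrt{1-p}-2)^3}.$$

This is a special case of a general formula. Let $q$ be a critical weight sequence and $M_\infty$ the infinite bipartite $q$-Boltzmann map of the plane (see Section 3). Let $W(z)=\sum_{\ell\ge0}W_\ell z^\ell$ be its disk function, with radius of convergence $1/c$, and let $V(z)=W(z)+2zW'(z)$. For $(p,r)\in(0,1]^2\setminus\{(1,1)\}$, put $u=1-p$, $s=(1-r)/r$ and
$$\varphi(z)=1-\frac{u}{W(z)}+szW(z),\qquad 
D(z)=\varphi(z)-2z\varphi'(z)=1-V(z)\Big(\frac{u}{W(z)^2}+sz\Big).$$
Finally, let $F=\varphi(1/c)$ and $\Delta=D(1/c)\in[-\infty,1)$.

**Theorem 3.** For every critical $q$, the following hold on $M_\infty$.

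1. There is almost surely an infinite cluster if $\Delta>0$, and almost surely none if $\Delta\le0$. Moreover
$$\Theta=rF^{3/2}\Delta_+^{1/2},\qquad \vartheta=p\,(\Delta_+/F)^{1/2}.$$
2. If $\Delta>0$, then $C$ conditioned to be infinite is the infinite Boltzmann map of another critical weight sequence.
3. If $\Delta<0$, then $D$ has a unique zero $\zeta\in(0,1/c)$, and
$$\chi=\frac{\varphi(\zeta)}{p\,V(\zeta)\,(1-c\zeta)^{3/2}} .$$

In particular, the site threshold in the plane is $1-W(1/c)^2/V(1/c)$, the value found in [10] for the half-plane. Whenever $V(1/c)<\infty$, the exponent $\beta$ is $1/2$, with no further assumption on $q$.

If $C$ is finite, let $2J$ be the degree of the face of $C$ that contains the infinite part of $M_\infty$. Otherwise put $J=\infty$.

**Theorem 4.** Suppose that $W_\ell\sim Kc^\ell\ell^{-a}$ with $K>0$ and $2<a\le5/2$. As $(p,r)$ approaches a point of the curve $\Delta=0$ from the side $\Delta<0$,
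$$\chi\sim K_1|\Delta|^{-\frac{3}{2(a-2)}} .$$
At each point of that curve, as $n\to\infty$,
$$\mathbb P^*(J>n)\sim K_2\,n^{-\frac{a-2}{2(a-1)}},\qquad \mathbb P^*(|C|>n)\sim K_3\,n^{-\frac{a-2}{a+1}} .$$
The constants $K_i$ are positive and depend on $q$ and on the point.

Bounded face degrees give $a=5/2$, and the three exponents are then $3$, $1/6$ and $1/7$. The values $\beta=1/2$, $\gamma=3$, $\delta=7$ are those predicted in the physics literature (see [15]).

To my knowledge, Theorems 1–4 are new, apart from the threshold in Theorem 1 and the thresholds for pure bond percolation.

### Method

Theorem 1 combines the explorations of [5] and [18] through a renewal argument. In the plane we use the gasket decomposition [7], as applied to percolation in [3, 12, 16]. The new step is to replace infinity by a marked face and to apply the cylinder formula both to the map and to the cluster. This gives the identity (12), which expresses the law of $J$ through a random walk. Theorems 2–4 are deduced from it.

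## 2. The half-plane: proof of Theorem 1

We use the following facts from [2], also listed in [5, Section 2]. The UIHPQ is locally finite, one-ended, and invariant under translation and reflection.

*Peeling* a boundary edge means revealing the face on it and removing that face with the finite regions it encloses. The peeled edge, together with $\mathcal R^-$ boundary edges on its left and $\mathcal R^+$ on its right, is replaced by a path of $\mathcal E$ edges of the face. If the edge is chosen using only revealed information, the remaining map is a UIHPQ independent of the past. The triples $(\mathcal E,\mathcal R^-,\mathcal R^+)$ are i.i.d., with
$$\mathbb E\mathcal E=2,\qquad \mathbb E\mathcal R^\pm=\tfrac12,\qquad \mathbb P(\mathcal R^\pm\ge1)=\tfrac29,\qquad \mathbb P(\mathcal E=2,\mathcal R^+=1)>0.$$

In both explorations below, we inspect the state of a vertex only when it is needed. Every peeled face is incident to an inspected closed vertex, which lies either in $[1,\infty)$ or on a face peeled earlier. Induction gives the following.

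**Barrier property.** Suppose a peeled face is incident to $w\in\mathbb Z$. Then $w$ is joined to an inspected closed vertex $i\ge1$ by a curve that, apart from $w$, runs only through peeled faces and inspected closed vertices. By planarity, every infinite simple path starting on $\mathbb Z$ strictly between $i$ and $w$ contains a vertex of this curve.

Assume for now that $5/9<p<1$.

### Step 1: Richier's walk

Let $[-m,0]$ be open and $(-\infty,-m)$ closed, and let every other vertex be open with probability $p$. Let $\pi_m$ be the probability that the cluster of $0$ is infinite. We claim that
$$\pi_0=\frac{9p-5}{4p},\qquad \lim_{m\to\infty}\pi_m=1. \tag{1}$$

Maintain an open boundary arc with left end $-m$ and $S$ vertices, with everything to its right uninspected. Inspect the next vertex $v$ on the right. If $v$ is open, $S$ increases by $1$. If $v$ is closed, repeatedly peel the edge to its right until a step has $\mathcal R^-\ge1$. Then $S$ decreases by $\mathcal R^--1$, which has mean $\frac94-1=\frac54$. So, until it reaches $(-\infty,0]$, $S$ is a random walk started at $m+1$ with drift
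$$\mu=p-\tfrac54(1-p)=\tfrac14(9p-5)>0.$$

If $S$ stays positive, infinitely many vertices join the cluster. Otherwise a peeled face touches some $w<-m$, and the barrier property shows that the cluster is finite. Hence $\pi_m$ is the probability that the walk stays positive, and $\pi_m\to1$.

For the unstopped walk, call $n$ a *last passage time* if $S_n=S_{n-1}+1$ and $S_{n'}\ge S_n$ for all $n'\ge n$. This event has probability $p\pi_0$. Each level above $S_0$ has exactly one last passage time, so these times have density $\mu$. The ergodic theorem gives $p\pi_0=\mu$, which proves (1).

By reflection, $\theta(p,p)=\pi_0$.

### Step 2: a renewal process

Now let $(-\infty,0]$ be open, and let each vertex of $[1,\infty)$ be open with probability $b$. We use the mirror image of the exploration in [5]. Place a cursor at $1$ and repeat the following.

- If the cursor vertex is open, move the cursor one step to the right along the current boundary.
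- If it is closed, peel the edge on its left. Among the vertices that were to the left of the cursor, take the rightmost one still on the boundary, and put the cursor on its right neighbour.

The boundary to the left of the cursor is always open. Call $j\in\{1,2,\dots\}$ *visited* if the cursor is ever at $j$.

At the first visit to $j$, the unexplored map is a fresh UIHPQ. Its boundary from the cursor onwards is $[j,\infty)$, and neither these vertices nor its inner vertices have been inspected. If $j$ is open, the next visited integer is $j+1$. If $j$ is closed, it is $j+G$, where the law of $G\in\{1,2,\dots,\infty\}$ depends on $p$ but not on $b$. Also $\mathbb P(G=1)>0$. The renewal theorem gives
$$\lim_{j\to\infty}\mathbb P(j\text{ is visited})=\frac1{b+(1-b)\mathbb EG}, \tag{2}$$
where the limit is $0$ if $\mathbb EG=\infty$.

Modify the configuration by making $j$ open, making $(j,\infty)$ closed, and resampling $(-\infty,0]$ with density $b$. Let $I_j$ be the event that the cluster of $j$ is then infinite. By translation invariance, $\mathbb P(I_j)=\theta(p,b)$.

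If $j$ is visited, this cluster contains a neighbour of $(-\infty,0]$. A finite cluster has finitely many neighbours, so translation invariance gives $\mathbb P(j\text{ is visited and }I_j\text{ fails})\to0$.

If $j$ is removed without being visited, the face that removes it touches some $w>j$. The barrier joins $w$ to some $i\in[1,j)$, and all its vertices are closed in the modified configuration. So $I_j$ fails.

Therefore the limit (2) equals $\theta(p,b)$, provided that
$$\text{almost surely, every } j\ge1 \text{ is eventually visited or removed.} \tag{3}$$

### Step 3: the mean of $G$

We first prove (3) for $b=p$. By (1), there is almost surely an $m$ and an infinite open path from $[-m,0]$ avoiding $(-\infty,-m)$. By the barrier property, $-m$ is never removed.

Suppose some $j$ is never visited or removed. The cursor cannot pass $j$, so there are infinitely many peeling steps. Each changes the length of the boundary between $-m$ and $j$ by $\mathcal E-1-\mathcal R^--\mathcal R^+$. These increments are i.i.d., centred and nondegenerate, so their partial sums are unbounded below. This is impossible for a length, so (3) holds.

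Now (1) and (2) give $p+(1-p)\mathbb EG=4p/(9p-5)$, that is,
$$\mathbb EG=\frac{9p}{9p-5}.$$
This also holds for $p=1$, because $G$ then has the law of $\mathcal R^+$ conditioned to be positive, with mean $9/4$.

In particular $G$ is almost surely finite, so (3) holds for every $b$. Substituting in (2) proves the formula for $p>5/9$. The formula tends to $0$ as $p\downarrow5/9$, and monotonicity in $p$ settles $p\le5/9$. ∎

## 3. Boltzmann maps

Maps are planar, bipartite and rooted. A map of *perimeter* $2\ell$ has a root face of degree $2\ell$, whose boundary need not be simple. Its other faces are *inner*. Given nonnegative weights $q=(q_k)_{k\ge1}$, let $w(m)$ be the product of $q_{\deg/2}$ over the inner faces of $m$. Let $W_\ell$ be the total weight of finite maps of perimeter $2\ell$, with $W_0=1$. Write $|m|$ for the number of vertices.

### Enumeration

Let $f(y)=\sum_k\binom{2k-1}{k}q_ky^k$, and let $R(t)$ be the power series solving $R(t)=t+f(R(t))$. The bijection of Bouttier, Di Francesco and Guitter [8] (see also [11]) gives
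$$\sum_{m\text{ of perimeter }2\ell}w(m)\,t^{|m|}=\binom{2\ell}{\ell}\int_0^tR(x)^\ell\,dx. \tag{4}$$
All coefficients are nonnegative, so this formal identity can be evaluated at any $q$, with values in $[0,\infty]$.

Put $R=R(1)$ and $c=4R$. By (4), $W_\ell^{1/\ell}\to c$. The sequence $q$ is *admissible* if $c<\infty$, and *critical* if in addition $f'(R)=1$.

For admissible $q$, the function $\psi(t)=R(t)/R$ is a probability generating function. Substituting $y=R(x)$ in (4) gives $W_\ell=\binom{2\ell}{\ell}\int_0^Ry^\ell(1-f'(y))\,dy$, and hence
$$\lim_{\ell\to\infty}\sqrt\pi\,\ell^{3/2}c^{-\ell}W_\ell=R\,(1-f'(R))=\frac1{\psi'(1)}. \tag{5}$$
So $W(1/c)<\infty$, and $q$ is critical exactly when this limit is $0$. If $q$ is critical with finite support, the same integral gives $W_\ell\sim Kc^\ell\ell^{-5/2}$.

Let $Z_{\ell,k}(t)$ be the derivative of (4) in $q_k$. It counts maps of perimeter $2\ell$ with a marked inner face of degree $2k$, the marked face having weight $1$. Since $\partial R(t)/\partial q_k=\binom{2k-1}{k}R(t)^kR'(t)$, we obtain the classical cylinder formula
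$$Z_{\ell,k}(t)=\binom{2\ell}{\ell}\binom{2k-1}{k}\frac{\ell}{\ell+k}\,R(t)^{\ell+k}. \tag{6}$$
Write $Z_{\ell,k}=Z_{\ell,k}(1)$ and $h(\ell)=2\ell\,4^{-\ell}\binom{2\ell}{\ell}$. For every admissible $q$,
$$\frac{Z_{\ell,k}}{Z_{1,k}}=c^{\ell-1}h(\ell)\,\frac{k+1}{k+\ell}. \tag{7}$$
The function $h$ is increasing, with $h(1)=1$, $h(\ell)\sim2\sqrt{\ell/\pi}$ and $\sum_{\ell\ge1}h(\ell)t^{\ell-1}=(1-t)^{-3/2}$.

### Random maps

We identify a rooted map with the map of perimeter $2$ obtained by slitting its root edge. Let $M_k$ be a rooted map with a marked face of degree $2k$, sampled according to the weights counted by $Z_{1,k}$. By (6),
$$\mathbb E\,t^{|M_k|}=\psi(t)^{k+1}. \tag{8}$$

For critical $q$, the infinite Boltzmann map $M_\infty$ was constructed in [6, 19]. It is locally finite and one-ended, with finite faces. When $q_2=1/12$ is the only nonzero weight, it is the UIPQ.

We use its spatial Markov property ([9], [11, Chapter 7]). Let $e$ be a finite map of perimeter $2$ with one *hole*, that is, a distinguished simple face of weight $1$. Let the hole have degree $2\ell$. Write $e\subset m$ if $m$ is obtained by gluing a map of perimeter $2\ell$ into the hole. Then
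$$\mathbb P(e\subset M_\infty)=w(e)\,c^{\ell-1}h(\ell),$$
and the conditional law of the glued map depends only on $\ell$. In a filled-in peeling exploration, the half-perimeter of the hole is the $h$-transform of an irreducible oscillating random walk killed on leaving $\{1,2,\dots\}$.

The next lemma collects standard facts, with proofs for completeness.

**Lemma 5.** Let $q$ be critical.

(a) Fix $d$. One can couple $M_k$ and $M_\infty$ so that, with probability tending to $1$ as $k\to\infty$, they contain a common $e$ whose hole contains the marked face and has no vertex within distance $d$ of $\rho$.

(b) In $M_\infty$ we have $\mathbb E[1/\deg\rho]=2/c$. The law of $M_\infty$ is invariant under moving the root to the next edge around $\rho$.

(c) An infinite percolation cluster exists in $M_\infty$ with probability $0$ or $1$.

*Proof.* (a) Peel by layers until no vertex within distance $d$ of $\rho$ is on the hole. At each step, fill in the parts that do not contain infinity, or the marked face in the case of $M_k$. In $M_\infty$ this terminates, and each possible outcome $e$ has probability $w(e)c^{\ell-1}h(\ell)$. In $M_k$ the same outcome has probability $w(e)Z_{\ell,k}/Z_{1,k}$. Apply (7) and Scheffé's lemma.

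(b) Count rooted maps with a marked corner in a face of degree $2k$, that face having weight $1$, with an extra factor $1/\deg\rho$. Summing first over the corner gives $2kZ_{1,k}\,\mathbb E[1/\deg_{M_k}\rho]$. Summing first over the root edge gives $\sum w(m)|m|$ over maps of perimeter $2k$, which equals $\binom{2k}{k}R^k$ by (4). Thus $\mathbb E[1/\deg_{M_k}\rho]=(k+1)/(2kR)$, which tends to $2/c$. Moving the root preserves the law of $M_k$. Both statements pass to the limit by (a).

(c) Let $g(\ell)$ be the probability that the infinite map glued into a hole of degree $2\ell$ has an infinite cluster. Deleting finitely many vertices and edges does not affect this event, so $hg$ is harmonic for the killed walk. For an irreducible oscillating walk on $\mathbb Z$ killed on leaving a half-line, nonnegative harmonic functions are unique up to a factor [13]. Hence $g$ is constant.

Given the map, the probability of an infinite cluster is $0$ or $1$, by Kolmogorov's law. Its conditional expectation given any initial part of the peeling by layers is the constant $g$. This peeling exhausts the map, so martingale convergence gives $g\in\{0,1\}$. ∎

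## 4. Maps with an open boundary, counted in two ways

Fix a critical $q$ and $(p,r)\in(0,1]^2\setminus\{(1,1)\}$. Let $v_\partial(m)$ and $e_\partial(m)$ be the numbers of distinct vertices and edges on the boundary of $m$. Put
$$Y_\ell=\sum_{m\text{ of perimeter }2\ell}w(m)\,p^{v_\partial(m)}r^{e_\partial(m)},\qquad Y_{\ell,k}=\frac{\partial Y_\ell}{\partial q_k}.$$
Thus $Y_\ell$ is the weight of percolated maps whose boundary vertices and edges are all open. The quantity $Y_{\ell,k}$ is the same weight with a marked inner face of degree $2k$.

### Decomposing along the boundary

**Lemma 6.** For $\ell,k\ge1$,
$$Y_\ell=\frac{r^{2\ell}}{\ell}[z^{\ell-1}]\,(\varphi W)'\varphi^{2\ell},\qquad 
Y_{\ell,k}=r^{2\ell}\sum_{n=1}^{\ell}Z_{n,k}\,[z^{\ell-n}]\varphi^{2\ell}. \tag{9}$$

*Proof.* Treat the $q_k$ as formal variables. Let $Y(x)=\sum_{\ell\ge0}Y_\ell x^\ell$, with $Y_0=p$. Let $U(y)$ count, by half-perimeter, the maps whose boundary is a cycle with distinct vertices and distinct edges.

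The root edge is either a bridge or lies on a unique simple cycle of the boundary. At each vertex of this bridge or cycle hangs an arbitrary map with a boundary, possibly a single vertex. Hence
$$Y=p+y/r+U(y),\qquad\text{where } y=r^2xY(x)^2 .$$
The case $p=r=1$ reads
$$W=1+y+U(y),\qquad\text{where } y=zW(z)^2 .$$
Both changes of variable are formally invertible, so we may regard $x$ and $z$ as series in the same variable $y$. Subtracting the two equations gives $Y=W-u+sy$. Therefore
$$Y(x)=\varphi(z)W(z),\qquad x=\frac{z}{r^2\varphi(z)^2}.$$
Lagrange inversion gives the first formula.

Let $\dot Y,\dot W,\dot U$ be the derivatives in $q_k$ at fixed $x,z,y$ respectively. At fixed $y$, the relation $x=y\,r^{-2}(p+y/r+U)^{-2}$ gives $\partial x/\partial q_k=-2x\dot U/Y$. Differentiating $Y(x)=p+y/r+U(y)$ at fixed $y$ therefore yields
$$\dot Y=\dot U\Big(1+\frac{2xY'(x)}{Y(x)}\Big)=\dot U\,\frac xy\,\frac{dy}{dx}.$$
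The same holds for $W$, so
$$\dot Y\,\frac{dx}{x}=\dot U\,\frac{dy}{y}=\dot W\,\frac{dz}{z}.$$
Multiply by $x^{-\ell}$ and take formal residues. This gives $Y_{\ell,k}=r^{2\ell}[z^\ell]\,\dot W\varphi^{2\ell}$, which is the second formula.

Finally, $1-1/W$ counts maps whose root vertex has exactly one corner in the root face. So $\varphi=p+u(1-1/W)+szW$ has nonnegative coefficients, and both identities can be evaluated at $q$. ∎

### Decomposing along the cluster

Take a percolated map with open boundary, and let $\mathfrak c$ be the cluster of the boundary. It is a map of the same perimeter $2\ell$.

Cutting along the contour of an inner face of $\mathfrak c$ of degree $2j$ produces a *piece*. A piece is a percolated map bounded by an open simple cycle of length $2j$, in which no edge off the cycle is both active and incident to the cycle. Conversely, one can glue arbitrary pieces into the inner faces of $\mathfrak c$. Once a corner is fixed in each face, this is a bijection.

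Give a piece the product of its face weights and of the probabilities of the states of its vertices and edges off the cycle. Let $P_j$ be the total weight of pieces of perimeter $2j$, and put
$$\tilde q_j=p^{j-1}r^jP_j.$$
Define $\delta_{j,k}$ in the same way as $\tilde q_j$, using pieces with a marked inner face of degree $2k$ and weight $1$. A tilde denotes an object defined from $\tilde q$ in place of $q$.

Suppose the inner faces of $\mathfrak c$ have degrees $2j_1,2j_2,\dots$. Then $\mathfrak c$ has $\ell+\sum j_i$ edges and, by Euler's formula, $\ell+1+\sum(j_i-1)$ vertices. So the configurations with cluster $\mathfrak c$ have total weight $p^{\ell+1}r^\ell\prod_i\tilde q_{j_i}$. If there is a marked face, the factor $\tilde q_j$ of the face of $\mathfrak c$ containing it is replaced by $\delta_{j,k}$. Summing over $\mathfrak c$ gives
$$Y_\ell=p^{\ell+1}r^\ell\,\tilde W_\ell,\qquad Y_{\ell,k}=p^{\ell+1}r^\ell\sum_{j\ge1}\delta_{j,k}\tilde Z_{\ell,j}. \tag{10}$$
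Since $Y_\ell\le W_\ell$, the sequence $\tilde W_\ell$ grows at most exponentially. So $\tilde q$ is admissible.

Let $\mathbb P^*_k$ be the law of percolation on $M_k$, conditioned on the root edge being active. Mark the face of $C$ that contains the marked face, and let $2J$ be its degree. The case $\ell=1$ of the decomposition shows that
$$\mathbb P_k^*(J=j)\propto\delta_{j,k}\tilde Z_{1,j},\qquad\text{and given }J=j,\ C\text{ has the law of }\tilde M_j. \tag{11}$$
This conditional law does not depend on $k$.

## 5. The key identity

Write $\varphi(z)=\sum_n\varphi_nz^n$. Then $\varphi_0=p$, $\varphi_1=uW_1+s>0$, and all $\varphi_n\ge0$. So
$$D(z)=p-\sum_{n\ge1}(2n-1)\varphi_nz^n$$
decreases strictly and continuously from $p$ to $\Delta$ on $[0,1/c]$. Let $\zeta=1/c$ if $\Delta\ge0$, and let $\zeta$ be the zero of $D$ otherwise.

Let $\xi_1,\xi_2,\dots$ be i.i.d. with generating function $\varphi(\zeta t)/\varphi(\zeta)$, and put
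$$N_\ell=\ell-\xi_1-\dots-\xi_{2\ell}.$$
This is a random walk with drift $D(\zeta)/\varphi(\zeta)=\Delta_+/F$. Its steps are at most $1$, and they take each of the values $0$ and $1$ with positive probability. Put $H(n)=(c\zeta)^{n-1}h(n)$ for $n\ge1$, and $H(n)=0$ for $n\le0$.

**Proposition 7.** We have $\tilde c=r\varphi(\zeta)^2/(p\zeta)$. For each finite $j$, $\mathbb P^*_k(J=j)\to\mathbb P^*(J=j)$ as $k\to\infty$. Under $\mathbb P^*$, given $J=j$, the cluster has the law of $\tilde M_j$. For every $\ell\ge1$,
$$\mathbb E^*\Big[\frac{J+1}{J+\ell}\Big]=\frac{\varphi(\zeta)^2}{p^2}\,\frac{\mathbb E H(N_\ell)}{h(\ell)}, \tag{12}$$
where the fraction on the left is $1$ when $J=\infty$.

*Proof.* Apply (7) to $\tilde q$. With (10) and (11), this gives
$$\frac{Y_{\ell,k}}{Y_{1,k}}=(pr\tilde c)^{\ell-1}h(\ell)\,\mathbb E_k^*\Big[\frac{J+1}{J+\ell}\Big].$$
Next, $[z^{\ell-n}]\varphi^{2\ell}=\varphi(\zeta)^{2\ell}\zeta^{n-\ell}\,\mathbb P(N_\ell=n)$ and $Y_{1,k}=p^2r^2Z_{1,k}$. Applying (7) to $q$ in (9) gives
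$$\frac{Y_{\ell,k}}{Y_{1,k}}=\Big(\frac{r^2\varphi(\zeta)^2}{\zeta}\Big)^{\ell-1}\frac{\varphi(\zeta)^2}{p^2}\,T_{\ell,k},\qquad 
T_{\ell,k}=\sum_{n=1}^\ell H(n)\,\frac{k+1}{k+n}\,\mathbb P(N_\ell=n).$$

Fix $k$ and compare exponential growth rates in $\ell$. The expectation in the first expression lies in $[1/\ell,1]$. Also $T_{\ell,k}\le h(\ell)$. For a lower bound there are two cases.

- If $\Delta>0$, then $H=h$ on the positive integers. So $T_{\ell,k}\ge\mathbb P(N_\ell\ge1)/\ell$, and $\mathbb P(N_\ell\ge1)\to1$.
- If $\Delta\le0$, the walk is centred and hence recurrent. So $\sum_\ell T_{\ell,k}\ge\sum_\ell\mathbb P(N_\ell=1)=\infty$.

In both cases $\limsup_\ell T_{\ell,k}^{1/\ell}=1$. Hence $pr\tilde c=r^2\varphi(\zeta)^2/\zeta$, as claimed, and
$$\mathbb E_k^*\Big[\frac{J+1}{J+\ell}\Big]=\frac{\varphi(\zeta)^2}{p^2}\,\frac{T_{\ell,k}}{h(\ell)}. \tag{13}$$

Now let $\mathfrak c$ be a finite rooted map with a marked face of degree $2j$. In $M_\infty$, mark the face of a finite cluster that contains the infinite part. Lemma 5(a) with $d>|\mathfrak c|$, together with (11), shows that
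$$\mathbb P^*(C=\mathfrak c)=\lim_k\mathbb P_k^*(C=\mathfrak c)=\lim_k\mathbb P^*_k(J=j)\,\mathbb P(\tilde M_j=\mathfrak c).$$
Choosing one $\mathfrak c$ with $\mathbb P(\tilde M_j=\mathfrak c)>0$ shows that $\mathbb P^*_k(J=j)$ converges. Summing over $\mathfrak c$ identifies the limit as $\mathbb P^*(J=j)$ and gives the conditional law.

So $J$ converges in law on the compact space $\mathbb N\cup\{\infty\}$, on which $j\mapsto(j+1)/(j+\ell)$ is continuous. Letting $k\to\infty$ in (13) gives (12). ∎

We record two consequences. Write $\varphi W=W-u+szW^2=\sum_n y_nz^n$, where $y_n\ge0$. The first formulas in (9) and (10), with the value of $\tilde c$, give
$$p\,\ell\,\tilde c^{-\ell}\,\tilde W_\ell=\sum_{n\ge1}n\,y_n\zeta^n\,\mathbb P(N_\ell=n). \tag{14}$$
Here $\sum_n ny_n\zeta^n=\zeta(\varphi W)'(\zeta)$ is finite. Indeed, either $\zeta<1/c$, or $\Delta\ge0$, which forces $V(1/c)<\infty$.

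Also, by (8),
$$\mathbb E^*\big[t^{|C|}\,\big|\,J=j\big]=\tilde\psi(t)^{j+1}\qquad(j<\infty). \tag{15}$$

## 6. Proofs of Theorems 3 and 2

**The percolation probability.** Let $\ell\to\infty$ in (12). The left side tends to $\mathbb P^*(J=\infty)$. On the right, $H(N_\ell)/h(\ell)\le1$, and this ratio tends almost surely to $(\Delta_+/F)^{1/2}$ by the law of large numbers. Hence
$$\mathbb P^*(|C|=\infty)=p^{-2}F^{3/2}\Delta_+^{1/2},$$
which is the formula for $\Theta$.

If $\Delta>0$, Lemma 5(c) gives an infinite cluster almost surely. Conversely, if an infinite cluster exists with positive probability, then opening a finite path from the root edge shows that $\Theta>0$. So there is almost surely none when $\Delta\le0$.

**The infinite cluster.** Let $\Delta>0$. The walk is transient, so $\sum_\ell\mathbb P(N_\ell=n)$ is bounded in $n$. By (14), $\sum_\ell\ell\,\tilde c^{-\ell}\tilde W_\ell<\infty$. The limit in (5) for $\tilde q$ is therefore $0$, so $\tilde q$ is critical.

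Let $g$ be a bounded function of a ball around the root. By Lemma 5(a) for $\tilde q$, we have $\mathbb Eg(\tilde M_j)\to\mathbb Eg(\tilde M_\infty)$. By the same lemma for $q$, together with (11) and Proposition 7,
$$\mathbb E^*g(C)=\lim_k\sum_j\mathbb P_k^*(J=j)\,\mathbb Eg(\tilde M_j)
=\sum_{j<\infty}\mathbb P^*(J=j)\,\mathbb Eg(\tilde M_j)+\mathbb P^*(J=\infty)\,\mathbb Eg(\tilde M_\infty).$$
The last sum equals $\mathbb E^*[g(C);J<\infty]$. So, given $J=\infty$, the cluster has the law of $\tilde M_\infty$. This proves part 2.

**The vertex density.** We may assume $\Delta>0$. Average over the edges leaving $\rho$ using the invariance in Lemma 5(b), and then apply Lemma 5(b) to $\tilde M_\infty$:
$$\mathbb E\Big[\frac{\mathbf 1\{\rho\text{ is in an infinite cluster}\}}{\deg\rho}\Big]
=p^2r\,\mathbb E^*\Big[\frac{\mathbf 1\{|C|=\infty\}}{\deg_C\rho}\Big]=\frac{2\Theta}{\tilde c}.$$
Since $\tilde c=rF^2c/p$, we get $\vartheta=\Theta c/\tilde c=p(\Delta/F)^{1/2}$. This completes part 1.

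**The mean cluster size.** Let $\Delta<0$. Then $J<\infty$ almost surely. The walk is centred, and its steps have finite variance $\tau^2$ because $\zeta<1/c$. By the local limit theorem, $\tau\sqrt{2\pi\ell}\,\mathbb P(N_\ell=n)$ is uniformly bounded and tends to $1$ for each $n$.

Multiply (12) by $\ell$ and let $\ell\to\infty$. Monotone convergence on the left and dominated convergence on the right give
$$\mathbb E^*[J+1]=\frac{\varphi(\zeta)^2}{2\sqrt2\,\tau\,p^2\,(1-c\zeta)^{3/2}}.$$
Similarly, (5) and (14) give
$$\frac1{\tilde\psi'(1)}=\frac{\zeta(\varphi W)'(\zeta)}{\sqrt2\,\tau p}=\frac{\varphi(\zeta)V(\zeta)}{2\sqrt2\,\tau p},$$
where we used $2\zeta\varphi'(\zeta)=\varphi(\zeta)$. By (15), $\chi=\tilde\psi'(1)\,\mathbb E^*[J+1]$. This proves part 3 and completes the proof of Theorem 3. ∎

**Proof of Theorem 2.** The cases $p\in\{0,1\}$ are trivial. For the UIPQ, $f(y)=y^2/4$, $R=2$ and $c=8$. Put $\sigma=\sqrt{1-8z}$. Summing (4) over $\ell$ gives
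$$W(z)=\int_0^1\frac{2(1-y)\,dy}{\sqrt{1-8zy}}=\frac{4(1+2\sigma)}{3(1+\sigma)^2},\qquad V(z)=\frac4{(1+\sigma)^2}.$$
For $r=1$ this yields $F=(3p+1)/4$ and $\Delta=(9p-5)/4$. The threshold and the formulas for $\Theta$ and $\vartheta$ follow.

For $p<5/9$, put $v=\sqrt{1-p}$. The equation $D(\zeta)=0$ reads $v=\frac{2(1+2\sigma)}{3(1+\sigma)}$. So at $z=\zeta$,
$$\sigma=\frac{3v-2}{4-3v},\qquad W=v(4-3v),\qquad V=(4-3v)^2,\qquad \varphi=\frac{4(1-v)}{4-3v}.$$
Hence $\chi=\varphi/(pV\sigma^3)=4/\big((1+v)(3v-2)^3\big)$. ∎

## 7. Proof of Theorem 4

Below, $\kappa$ denotes a positive constant that may change from one occurrence to the next. We use Karamata's Abelian and Tauberian theorems [4, Section 1.7 and Theorem 8.1.6]. The hypothesis gives $W'(1/c)<\infty$ and
$$W'(1/c)-W'(z)\sim\kappa\,(1-cz)^{a-2}\qquad(z\uparrow1/c). \tag{16}$$

**Mean size.** Since $|\Delta|=D(\zeta)-D(1/c)\ge\varphi_1(1/c-\zeta)$, we have $\zeta\to1/c$ as $(p,r)$ approaches the critical point. The factor $u/W^2+sz$ in the formula for $D$ is Lipschitz in $z$, locally uniformly in $(p,r)$, and is positive at $1/c$. So (16) gives $|\Delta|\sim\kappa(1-c\zeta)^{a-2}$. The claim for $\chi$ follows from part 3 of Theorem 3.

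**The critical walk.** From now on $\Delta=0$, so $\zeta=1/c$, $\mathbb E\xi_1=1/2$ and $J<\infty$ almost surely. Put $\alpha=a-1\in(1,3/2]$. The function $\varphi$ is a smooth function of $(z,W)$ with positive derivative in $W$. So (16) gives
$$\mathbb Ee^{-x\xi_1}=1-x/2+(\kappa+o(1))\,x^\alpha\qquad(x\downarrow0),$$
and hence $\mathbb P(\xi_1>n)\sim\kappa n^{-\alpha}$.

Thus $N_\ell/\ell^{1/\alpha}$ converges in law to a centred $\alpha$-stable variable, whose density is positive on $\mathbb R$. The expansion also shows that $\mathbb E\exp(N_\ell/\ell^{1/\alpha})$ is bounded. By uniform integrability,
$$\mathbb EH(N_\ell)\sim\kappa\,\ell^{1/(2\alpha)}.$$

**Perimeter.** Put $\eta=\frac12-\frac1{2\alpha}=\frac{a-2}{2(a-1)}$. By (12) and monotonicity in $x$,
$$x\int_0^\infty\frac{\mathbb P^*(J+1>y)}{(x+y)^2}\,dy=\mathbb E^*\Big[\frac{J+1}{J+1+x}\Big]\sim\kappa\,x^{-\eta}\qquad(x\to\infty).$$
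The Tauberian theorem for Stieltjes transforms gives $\int_0^y\mathbb P^*(J+1>x)\,dx\sim\kappa y^{1-\eta}$. The monotone density theorem then gives $\mathbb P^*(J>n)\sim K_2n^{-\eta}$.

**Volume.** By Gnedenko's local limit theorem, $\ell^{1/\alpha}\mathbb P(N_\ell=n)$ is uniformly bounded and has the same positive limit for each fixed $n$. So (14) gives $\tilde W_\ell\sim\kappa\,\tilde c^{\,\ell}\ell^{-1-1/\alpha}$. By (4),
$$\int_0^1\tilde\psi(t)^\ell\,dt\sim\kappa\,\ell^{-\lambda},\qquad\text{where }\lambda=\tfrac12+\tfrac1\alpha.$$

The integral is the Laplace transform at $\ell$ of $-\log\tilde\psi(T)$, where $T$ is uniform on $[0,1]$. Hence $\mathbb P(-\log\tilde\psi(T)\le\varepsilon)\sim\kappa\varepsilon^\lambda$ as $\varepsilon\downarrow0$. For $\varepsilon=-\log\tilde\psi(t)$ this probability equals $1-t$, because $\tilde\psi$ is strictly increasing. Therefore
$$1-\tilde\psi(t)\sim\kappa(1-t)^{1/\lambda}\qquad(t\uparrow1).$$

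Combining this with (15) and the tail of $J$,
$$1-\mathbb E^*t^{|C|}=1-\mathbb E^*\big[\tilde\psi(t)^{J+1}\big]\sim\kappa\,(1-\tilde\psi(t))^\eta\sim\kappa\,(1-t)^{\eta/\lambda}.$$
Since $\eta/\lambda=\frac{a-2}{a+1}\in(0,1)$, the Tauberian theorem gives $\mathbb P^*(|C|>n)\sim K_3\,n^{-(a-2)/(a+1)}$. ∎
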